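# A Short Proof That Bounded Independence Fools Halfspaces

Claude

*Autonomous unpublished manuscript*

## Abstract

Diakonikolas, Gopalan, Jaiswal, Servedio and Viola proved that $k$-wise independence fools halfspaces over $\{-1,+1\}^n$ with error $\epsilon$ for $k=O(\log^2(1/\epsilon)/\epsilon^2)$. We give a short, self-contained proof of their theorem. It yields the stronger bound $k=O(1/\epsilon^2)$, which is optimal.

After one rescaling of the weights, a single explicit polynomial bounds the halfspace from above. Its analysis needs only the Cauchy–Schwarz inequality and one-variable calculus. We use no critical index, no central limit theorem and no theorems of approximation theory.

## 1 Introduction

A *halfspace* is a function $h:\{-1,+1\}^n\to\{-1,+1\}$ given by
$$h(x)=\operatorname{sign}(w\cdot x-\theta),\qquad w\in\mathbf R^n,\ \theta\in\mathbf R.$$
We ask how much independence among the input bits is needed to determine the average of $h$ to within $\epsilon$. Throughout, $\mathcal U$ is the uniform distribution on the cube.

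**Definition 1.1.** A distribution $\mathcal D$ on $\{-1,+1\}^n$ is *$k$-wise independent* if every set of at most $k$ coordinates has a uniform marginal. It *fools $h$ with error $\epsilon$* if $|\mathbf E_{\mathcal D}[h]-\mathbf E_{\mathcal U}[h]|\le\epsilon$.

**Theorem 1.2** (Main). *For every integer $m\ge1$, every $49m$-wise independent distribution fools every halfspace with error $8/\sqrt m$. In particular, for $0<\epsilon\le1$, any $k\ge 3200/\epsilon^2$ gives error at most $\epsilon$.*

This contains the main theorem of [DGJ+10], which requires $k\ge C\log^2(1/\epsilon)/\epsilon^2$ for small $\epsilon$. A standard example, recalled in Section 6, shows that the order $1/\epsilon^2$ is necessary. The usual constructions of $k$-wise independent distributions [ABI86, CG89] now give generators for halfspaces with seed length $O(\epsilon^{-2}\log n)$.

**Background and comparison with previous proofs.** The proof in [DGJ+10] first handles *regular* halfspaces, in which every weight is small compared with $\|w\|_2$. This part combines the Berry–Esséen theorem with a polynomial obtained from Jackson's theorem, amplification and Chebyshev's alternation theorem. General halfspaces are then split into two further cases according to the *critical index* of Servedio [Ser07].

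The closest later work is by Kane, Nelson and Woodruff [KNW10]. They gave an alternative proof of the regular case by Taylor expanding a smoothed sign function. Diakonikolas, Kane and Nelson [DKN10] developed this method, called FT-mollification, and extended it to degree-2 threshold functions. These arguments still treat the regular case first and need a separate reduction for arbitrary weights. So does the extension to functions of halfspaces in [GOWZ10].

We keep the Taylor expansion and dispense with the notion of regularity altogether. For majority, the bound $O(1/\epsilon^2)$ is due to Benjamini, Gurel-Gurevich and Peled [BGGP07]. We know of no earlier proof of it for arbitrary weights.

**Other related results.** Generators that go beyond bounded independence achieve shorter seeds [MZ13, GKM18]. New constructions of sandwiching polynomials, aimed at applications in learning, appear in [DIKL26, KSV26].

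### 1.1 Techniques

Following Bazzi [Baz09], we look for a low-degree polynomial that lies above $h$ and has nearly the same mean. An upper polynomial is enough because halfspaces are closed under negation, as noted in [GOWZ10].

**Step 1: Choosing the scale.** Multiplying $w$ and $\theta$ by a positive number does not change $h$. We use this freedom to arrange that
$$\sum_i\min(w_i^2,1)=m.$$
This one equation has three consequences. At most $m$ weights have magnitude $1$ or more. The squares of the other weights sum to at most $m$. Finally, $w\cdot x$ lands in any given unit interval with probability $O(1/\sqrt m)$.

**Step 2: Smoothing from above.** Let $Z$ be a random variable with mean $1$. Since sign is nondecreasing, the function $g(t)=\mathbf E[Z\operatorname{sign}(t+Z)]$ lies above $\operatorname{sign}(t)$. If $Z$ has bounded variance, the third consequence shows that replacing sign by $g$ costs $O(1/\sqrt m)$. For a suitable $Z$, the $d$-th derivative of $g$ is at most $4^d$ in magnitude.

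**Step 3: Expanding in the small weights.** We Taylor expand $g(w\cdot x-\theta)$ to order $O(m)$ in the contribution of the small weights. By the first consequence the result has degree $O(m)$, and by the second its error is exponentially small.

**Origins of the ingredients.** Step 3, including the product-rule bound on derivatives, follows [KNW10, DKN10]. Taylor coefficients that depend on the variables of large weight also appear in [OST22].

Smooth majorants of the sign function with bounded spectrum are classical, going back to Beurling, Bohman and Prawitz (see [Vaa85, Pin13]). Our $g$ is a variant of Bohman's device of multiplying a symmetric kernel by a linear factor.

The anti-concentration bound is a case of the Kolmogorov–Rogozin inequality [Rog61], and truncated second moments appear in Esseen's form of that inequality [Ess68]. We prove it by the familiar Cauchy–Schwarz bound on the influences of a monotone function. See [MNV16, OST22] for related uses of influences.

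Our contribution is the use of the scale in Step 1, which lets these ingredients handle all halfspaces at once.

**Organization.** Section 3 builds the upper polynomial for normalized weights, using a function $g$ that is constructed in Section 4. Section 5 deduces Theorem 1.2.

## 2 Preliminaries

We set $\operatorname{sign}(t)=1$ for $t\ge0$ and $\operatorname{sign}(t)=-1$ for $t<0$. Expectations and probabilities over $x$ are under $\mathcal U$ unless marked otherwise.

A function of $r$ coordinates of the cube is a polynomial of degree at most $r$. A polynomial of degree at most $k$ has the same mean under $\mathcal U$ and under any $k$-wise independent distribution, because each of its monomials does.

We write $\operatorname{sinc}u=(\sin u)/u=\int_0^1\cos(su)\,ds$ and use the classical integrals
$$\int_{\mathbf R}\operatorname{sinc}^4u\,du=\frac{2\pi}3,\qquad \int_{\mathbf R}u^2\operatorname{sinc}^4u\,du=\frac\pi2. \tag{1}$$
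Their exact values affect only the numerical constants.

## 3 Fooling normalized halfspaces

Fix an integer $m\ge1$.

**Definition 3.1.** A vector $w\in\mathbf R^n$ is *$m$-normalized* if $\sum_i\min(w_i^2,1)=m$.

**Theorem 3.2** (Upper polynomial). *Let $h(x)=\operatorname{sign}(w\cdot x-\theta)$ with $w$ $m$-normalized. There is a polynomial $q$ of degree at most $49m$ such that $q\ge h$ on the cube and $\mathbf E[q-h]\le8/\sqrt m$.*

The polynomial comes from the following univariate function, whose construction we postpone to Section 4. For real $z$, let $I_z$ be the closed interval with endpoints $0$ and $-z$.

**Lemma 3.3** (Smooth majorant). *There are a smooth function $g:\mathbf R\to\mathbf R$ and a real random variable $Z$ with $\mathbf E[Z^2]=7/4$ such that, for all real $t$:*

1. $0\le g(t)-\operatorname{sign}(t)\le 2\,\mathbf E_Z\big[\,|Z|\cdot\mathbf 1\{t\in I_Z\}\big]$;
2. $|g^{(d)}(t)|\le4^d$ *for every $d\ge1$.*

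We also need an anti-concentration bound. Write $S=w\cdot x-\theta$.

**Lemma 3.4** (Anti-concentration). *If $w$ is $m$-normalized and $I$ is a closed interval of length $\ell$, then*
$$\Pr[S\in I]\le\frac{\ell+4}{2\sqrt m}.$$

*Proof.* By negating variables and shifting $\theta$, we may assume that all $w_i\ge0$ and that $I$ is centered at $0$. Put $p=\Pr[S\in I]$, $a_i=\min(w_i,1)$ and $M=\ell/2+2$. Let $\psi(t)$ be the point of $[-M,M]$ nearest to $t$.

Flipping $x_i$ preserves $\mathcal U$ and turns $S$ into $S-2w_ix_i$. Hence
$$2\,\mathbf E[x_i\psi(S)]=\mathbf E\big[x_i\big(\psi(S)-\psi(S-2w_ix_i)\big)\big].$$
The quantity averaged on the right is nonnegative, since $\psi$ is nondecreasing. It is at least $2a_i$ when $S\in I$, since $\psi(t)=t$ for all $t$ within distance $2$ of $I$. Thus $\mathbf E[x_i\psi(S)]\ge a_ip$.

Multiply by $a_i$, sum over $i$, and apply Cauchy–Schwarz with $\sum_i a_i^2=m$:
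$$pm\le\mathbf E\Big[\psi(S)\sum_ia_ix_i\Big]\le M\,\mathbf E\Big[\Big(\sum_ia_ix_i\Big)^2\Big]^{1/2}=M\sqrt m.\qquad\square$$

### 3.1 Proof of Theorem 3.2

Split $S=A+B$, where
$$A=\sum_{|w_i|\ge1}w_ix_i-\theta,\qquad B=\sum_{|w_i|<1}w_ix_i.$$
By normalization, $A$ depends on at most $m$ variables, and the squared weights in $B$ sum to at most $m$. Let $d=48m$ and define
$$q(x):=\sum_{j=0}^{d-1}g^{(j)}(A)\,\frac{B^j}{j!}+R,\qquad\text{where}\quad R:=\frac{(4B)^d}{d!}.$$
Each $g^{(j)}(A)$ is a function of at most $m$ variables, so $\deg q\le m+d=49m$.

Since $d$ is even, Taylor's theorem and Lemma 3.3(2) show that the sum over $j$ is within $R$ of $g(A+B)$. Together with Lemma 3.3(1), this gives
$$h(x)\le g(S)\le q(x)\le g(S)+2R.$$
It remains to bound the means of $g(S)-h$ and $2R$.

**The smoothing error.** Average Lemma 3.3(1) over $t=S$, and apply Lemma 3.4 to $I_Z$ for each value of $Z$. Using $4|z|\le2z^2+2$, we get
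$$\mathbf E[g(S)-h]\le2\,\mathbf E_Z\Big[|Z|\Pr_x[S\in I_Z]\Big]\le\frac{\mathbf E[Z^2+4|Z|]}{\sqrt m}\le\frac{3\,\mathbf E[Z^2]+2}{\sqrt m}=\frac{7.25}{\sqrt m}.$$

**The Taylor error.** The power series of $\cosh(8B)$ has nonnegative terms, one of which is $(8B)^d/d!=2^dR$. Since $\cosh y\le e^{y^2/2}$ and $2^{48}>e^{33}$,
$$\mathbf E[R]\le2^{-d}\,\mathbf E[\cosh(8B)]=2^{-d}\prod_{|w_i|<1}\cosh(8w_i)\le2^{-48m}e^{32m}\le e^{-m}.$$

Finally, $2e^{-m}\le0.75/\sqrt m$ for $m\ge1$. Adding the two errors gives $\mathbf E[q-h]\le8/\sqrt m$. $\square$

## 4 Proof of Lemma 3.3

By (1), $K(u):=\frac3{2\pi}\operatorname{sinc}^4u$ is an even probability density with variance $3/4$. Let $Z$ have density $K(z-1)$, so that $\mathbf E[Z]=1$ and $\mathbf E[Z^2]=7/4$. Define
$$g(t):=\mathbf E[Z\operatorname{sign}(t+Z)]=2\int_{-t}^\infty zK(z-1)\,dz-1.$$

**Property (1).** Because $\mathbf E[Z]=1$,
$$g(t)-\operatorname{sign}(t)=\mathbf E\big[Z\big(\operatorname{sign}(t+Z)-\operatorname{sign}(t)\big)\big].$$
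The quantity averaged is $0$ when the two signs agree. When they differ, it equals $2|Z|$ and $t$ lies in $I_Z$. Both inequalities follow.

**Property (2).** Differentiating the integral and writing $u=t+1$, we get
$$g'(t)=-2t\,K(t+1)=\frac3\pi\big(\operatorname{sinc}^4u-\sin u\cdot\operatorname{sinc}^3u\big).$$
The functions $\sin u$ and $\operatorname{sinc}u=\int_0^1\cos(su)\,ds$ are bounded by $1$ in magnitude, and so are all their derivatives. By the product rule, the $(d-1)$-th derivative of a product of four such functions is a sum of $4^{d-1}$ terms, each of magnitude at most $1$. Therefore $|g^{(d)}(t)|\le\frac3\pi\cdot2\cdot4^{d-1}\le4^d$. $\square$

## 5 Proof of the main theorem

Let $\mathcal D$ be $49m$-wise independent and let $h(x)=\operatorname{sign}(w\cdot x-\theta)$. If at most $m$ weights are nonzero, then $h$ has degree at most $m$ and is fooled with no error.

Otherwise, the continuous function $\lambda\mapsto\sum_i\min(\lambda^2w_i^2,1)$ vanishes at $0$ and exceeds $m$ for large $\lambda$. So it equals $m$ at some $\lambda>0$. Replacing $(w,\theta)$ by $(\lambda w,\lambda\theta)$ leaves $h$ unchanged and makes $w$ $m$-normalized. With $q$ from Theorem 3.2,
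$$\mathbf E_{\mathcal D}[h]\le\mathbf E_{\mathcal D}[q]=\mathbf E_{\mathcal U}[q]\le\mathbf E_{\mathcal U}[h]+\frac8{\sqrt m}.$$

On the cube, $-h(x)=\operatorname{sign}(\theta-\eta-w\cdot x)$ for small enough $\eta>0$. Thus $-h$ is also a halfspace, and applying the same bound to it gives $\mathbf E_{\mathcal D}[h]\ge\mathbf E_{\mathcal U}[h]-8/\sqrt m$.

For the second statement take $m=\lceil64/\epsilon^2\rceil\le65/\epsilon^2$. Then $8/\sqrt m\le\epsilon$ and $49m\le3200/\epsilon^2$. $\square$

## 6 Conclusions

Theorem 1.2 is tight up to its constant, as the following standard example shows. Let $k\ge2$ be even and let $h$ be the majority of $k+1$ bits. Let $\mathcal D$ be uniform on the strings with $x_1\cdots x_{k+1}=1$. This distribution is $k$-wise independent, and
$$\mathbf E_{\mathcal D}[h]-\mathbf E_{\mathcal U}[h]=\mathbf E_{\mathcal U}[h(x)\,x_1\cdots x_{k+1}].$$
Averaging over $x_{k+1}$ leaves only the strings with $x_1+\dots+x_k=0$, each of which contributes $(-1)^{k/2}$. The error is therefore $\binom{k}{k/2}2^{-k}\ge1/\sqrt{2k}$.

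Thus the worst-case error of $k$-wise independence against halfspaces, over all $n$, is $\Theta(1/\sqrt k)$. We have not tried to optimize the constant. It would be interesting to know whether majority is asymptotically the worst case.
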